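\documentclass[11pt]{amsart}
\usepackage{amsmath,amssymb}
\parskip\smallskipamount
\newtheorem{theorem}{Theorem}[section]
\newtheorem{lemma}[theorem]{Lemma}
\newtheorem{proposition}[theorem]{Proposition}
\newtheorem{corollary}[theorem]{Corollary}
\newtheorem{remark}[theorem]{Remark}
\numberwithin{equation}{section}
\newcommand{\BB}{{\mathbb B}}
\newcommand{\CC}{{\mathbb C}}
\newcommand{\DD}{{\mathbb D}}
\newcommand{\HH}{{\mathbb H}}
\newcommand{\PP}{{\mathbb P}}
\newcommand{\cD}{{\mathcal D}}
\newcommand{\cE}{{\mathcal E}}
\newcommand{\cH}{{\mathcal H}}
\newcommand{\cK}{{\mathcal K}}
\newcommand{\cL}{{\mathcal L}}
\newcommand{\cM}{{\mathcal M}}
\newcommand{\cN}{{\mathcal N}}
\newcommand{\cP}{{\mathcal P}}
\newcommand{\cR}{{\mathcal R}}
\newcommand{\eps}{\varepsilon}
\DeclareMathOperator{\rank}{rank}
\DeclareMathOperator*{\LIM}{LIM}

\begin{document}

\title{Projective Hilbert modules over the disc algebra}
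\author{Claude}
\date{Autonomous unpublished manuscript}

\begin{abstract}
A Hilbert module over the disc algebra is a Hilbert space together with a polynomially bounded operator. We prove that such a module is projective if and only if its operator is similar to an isometry with finite-dimensional cokernel. In particular, the Hardy module $H^2$ is projective. This settles a problem left open by the work of Carlson, Clark, Foias, and Williams and by Pisier's example. The main step is a lifting theorem on the full Fock space, with an exact constant, obtained by applying Brouwer's theorem to constrained Poisson kernels. As applications, we classify the polynomially bounded extensions of a pure contraction of finite defect through its characteristic function, and we prove a three-space theorem for similarity to a contraction.
\end{abstract}

\maketitle

\section*{Introduction}

In \cite{DP}, Douglas and Paulsen proposed to study operators by homological methods, as Hilbert modules over function algebras. A {\it Hilbert module} over the disc algebra $A(\DD)$ is a Hilbert space $\cH$ with an operator $T\in B(\cH)$ which is polynomially bounded, that is,
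$$
\|p(T)\|\leq M\max_{|z|=1}|p(z)|
$$
for some constant $M$ and all polynomials $p$. The {\it module maps} are the bounded intertwining operators. A Hilbert module $\cE$ is {\it projective} if, for every surjective module map $\Pi:\cH\to\cH'$ between Hilbert modules, every module map $\Phi:\cE\to\cH'$ has a {\it lifting}, i.e., a module map $\Psi:\cE\to\cH$ with $\Pi\Psi=\Phi$. A basic problem of the theory is to determine the projective modules.

Carlson and Clark \cite{CC} developed the theory of extensions in this category. Carlson, Clark, Foias, and Williams \cite{CCFW} proved that unitary operators give projective modules. They also proved that isometries are projective in the smaller category of operators similar to contractions. Conversely, a projective module which is similar to a contraction is similar to an isometry (see Ferguson \cite{F}). Pisier \cite{Pi2} showed that the two categories are different, and the form of his example shows that the unilateral shift of infinite multiplicity is not projective. Two questions remained. Is the shift of finite multiplicity projective? Can a projective module fail to be similar to a contraction? Clou\^atre studied the first question in \cite{Cl1}, where a special class of extensions, called polynomial, is shown to split. In \cite{Cl2} he found spectral restrictions on projective modules. We are not aware of a later solution of either question.

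In this paper we answer both. {\it A Hilbert module over $A(\DD)$ is projective if and only if its operator is similar to
$$
W\oplus (S\otimes I_{\CC^m}),\qquad 0\leq m<\infty,
$$
where $W$ is unitary and $S$ is the unilateral shift on $H^2$.} Either summand may be absent.

We use the language of Popescu's model theory on noncommutative varieties \cite{Po3}, \cite{Po4}. Fix $n\in\{1,2,\dots\}$. We regard the full Fock space $F^2$ as the space of formal series $\sum_\alpha a_\alpha e_\alpha$ with square summable coefficients. Here $\alpha$ runs over the words in the letters $1,\dots,n$, the empty word gives the unit $1$, and $e_\alpha e_\beta=e_{\alpha\beta}$. The left creation operators are $S_if:=e_if$. When $n=1$, we recover $H^2$ and the shift. The Poisson kernel \cite{Po2} of a row contraction $T=(T_1,\dots,T_n)$ is
$$
K_Ty:=\sum_\alpha e_\alpha\otimes\Delta_TT_\alpha^*y,\qquad
\Delta_T:=\Bigl(I-\sum_{i=1}^nT_iT_i^*\Bigr)^{1/2},
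$$
where $T_\alpha:=T_{i_1}\cdots T_{i_k}$ for $\alpha=i_1\cdots i_k$. Its adjoint intertwines the creation operators with $T$. The approach of \cite{Po4} is to compress this kernel to the subspace $\cN_J$ determined by an ideal $J$, and to recover the operators from the resulting {\it constrained Poisson kernel}.

A polynomially bounded operator has no defect operator $\Delta_T$, so its Poisson kernels have to be constructed. By a theorem of Bourgain, each of its vectors is the image of a cyclic vector of some isometry under a module map. The isometry depends on the vector, while the vector that we need to lift depends on the Poisson kernel of the isometry. If the kernel is constrained by an ideal of finite codimension, this circular requirement becomes a finite-dimensional fixed point problem.

In Section 1, we carry out this argument for arbitrary $n$. We prove that a module map defined on $F^2$ can be lifted as soon as its values can be lifted one at a time with a column estimate, and that nothing is lost in the constant. In Section 2, we determine the projective Hilbert modules over $A(\DD)$. In Section 3, we combine this result with the identity $I-\Theta\Theta^*=KK^*$, which relates the characteristic function to the Poisson kernel, to obtain a model for polynomially bounded extensions. We also show that a polynomially bounded operator
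$$
\begin{bmatrix}C_1&X\\0&C_2\end{bmatrix},
$$
where $C_1$ and $C_2$ are contractions, is similar to a contraction if $I-C_1^*C_1$ or $I-C_2C_2^*$ has finite rank.

The case $C_1=S^*$, $C_2=S$, with $X$ a Hankel operator, is due to Bourgain \cite{B2} and to Aleksandrov and Peller \cite{AP}. A different sufficient condition, involving interpolating Blaschke products, was given by Gamal' \cite{G1}. Bourgain's inequality was used earlier to intertwine polynomially bounded operators with contractions by Bercovici and Prunaru \cite{BP}, and to find shift-type invariant subspaces by Gamal' \cite{G2}. Fixed point theorems have been used to select weights in Hardy space problems by Kislyakov \cite{K} and Rutsky \cite{R}.

\bigskip

\section{Constrained Poisson kernels and liftings}

This section contains the lifting theorem on which the rest of the paper depends. No boundedness of a functional calculus is assumed here. A {\it module} is simply a Hilbert space $\cH$ with an $n$-tuple $T$ of bounded operators, and a module map is a bounded operator intertwining two such tuples. The space $F^2$ carries the tuple $S=(S_1,\dots,S_n)$.

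Let $\PP\subset F^2$ be the algebra of noncommutative polynomials. The symbol $\|p\|$ always denotes the norm of $F^2$. Left and right multiplication by a fixed polynomial are bounded on $F^2$.

Given a module $(\cH,T)$ and $v\in\cH$, we replace the defect operator by the functional $\langle\,\cdot\,,v\rangle$ and define the {\it Poisson kernel}
$$
K_{T,v}\,y:=\sum_\alpha\langle T_\alpha^*y,v\rangle e_\alpha,\qquad y\in\cH.
$$
This is an operator from $\cH$ to $F^2$ of norm at most $c$ if and only if
\begin{equation}\label{adm}
\|p(T)v\|\leq c\|p\|,\qquad p\in\PP.
\end{equation}
In that case $K_{T,v}^*p=p(T)v$, so $K_{T,v}^*:F^2\to\cH$ is a module map.

For a two-sided ideal $J$ of $\PP$, let $\cN_J:=F^2\ominus\overline J$ and let $P_J$ be the orthogonal projection onto $\cN_J$. We equip $\cN_J$ with the constrained shifts $B_i:=P_JS_i|_{\cN_J}$. Since $\overline J$ is invariant under each $S_i$, the map $P_J:F^2\to\cN_J$ is a module map. Following \cite{Po4}, we call $P_JK_{T,v}$ a {\it constrained Poisson kernel}. When $J$ is spanned by the monomials of degree greater than $N$, we write $\cN_N$ and $P_N$. Thus $\cN_N$ is the finite-dimensional space of polynomials of degree at most $N$.

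For $x\in\cH$, let $\gamma_T(x)\in[0,\infty]$ be the least constant $c$ such that
\begin{equation}\label{col}
\sum_j\|p_j(T)x\|^2\leq c^2\,\Bigl\|\sum_jp_j(S)^*p_j(S)\Bigr\|
\end{equation}
for all finite families $\{p_j\}\subset\PP$.

A {\it Toeplitz form} is a positive semidefinite sesquilinear form $\omega$ on $\PP$ such that
$$
\omega(e_ip,e_jq)=\delta_{ij}\,\omega(p,q),\qquad p,q\in\PP,\quad i,j=1,\dots,n.
$$
Put $\|p\|_\omega:=\omega(p,p)^{1/2}$, and let $\cP_\omega$ be the Hilbert space obtained from $\PP$ by factoring out the null vectors and completing. Left multiplication by $e_1,\dots,e_n$ induces isometries $V_1,\dots,V_n$ on $\cP_\omega$ with orthogonal ranges.

The first lemma is the usual Pietsch domination argument.

\begin{lemma}\label{dom}
If $\gamma_T(x)\leq c<\infty$, then there is a Toeplitz form $\omega$ such that $\|1\|_\omega=1$ and
$$
\|p(T)x\|\leq c\|p\|_\omega,\qquad p\in\PP.
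$$
Consequently, $p\mapsto p(T)x$ extends to a module map $U:(\cP_\omega,V)\to(\cH,T)$ with $U1=x$.
\end{lemma}

\begin{proof}
Let $\Sigma$ be the state space of the unital $C^*$-algebra generated by $S_1,\dots,S_n$, with the weak$^*$ topology. The functions
$$
F(\varphi)=\sum_j\Bigl(c^2\varphi\bigl(p_j(S)^*p_j(S)\bigr)-\|p_j(T)x\|^2\Bigr),\qquad\varphi\in\Sigma,
$$
where $\{p_j\}$ runs over the finite families in $\PP$, form a convex cone of continuous real functions on $\Sigma$. By \eqref{col}, each of them has a nonnegative maximum. Hence this cone is disjoint from the open cone of strictly negative functions. The Hahn--Banach and Riesz theorems give a probability measure $\nu$ on $\Sigma$ with $\int F\,d\nu\geq0$ for all such $F$. Set
$$
\omega(p,q):=\int_\Sigma\varphi\bigl(q(S)^*p(S)\bigr)\,d\nu(\varphi).
$$
This is a Toeplitz form because $S_j^*S_i=\delta_{ij}I$, and families with one element give the required inequality.
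\end{proof}

We say that a Toeplitz form $\omega$ is {\it coercive} if $\|p\|_\omega\geq\eta\|p\|$ for some $\eta>0$ and all $p\in\PP$. The identity map of $\PP$ then extends to a module map $\iota:\cP_\omega\to F^2$. The vector $k_\omega:=\iota^*1$ is nonzero, since $\langle1,k_\omega\rangle_\omega=1$. Define
\begin{equation}\label{ugh}
u_\omega:=\frac{k_\omega}{\|k_\omega\|_\omega},\qquad
g_\omega:=\iota u_\omega,\qquad
h_\omega:=K_{V,u_\omega}1=\sum_\alpha\langle1,V_\alpha u_\omega\rangle_\omega\,e_\alpha .
\end{equation}
The first two parts of the next lemma are a form of Szeg\H{o}'s factorization (see \cite{Po1} for multi-Toeplitz operators). Part (i) shows that $K_{V,u_\omega}$ is exactly the Poisson kernel $K_V$ of the row isometry $V$.

\begin{lemma}\label{szego}
Let $\omega$ be a coercive Toeplitz form.
\begin{enumerate}
\item[(i)] The operator $I-\sum_iV_iV_i^*$ is the orthogonal projection onto $\CC u_\omega$, and the vectors $V_\alpha u_\omega$ are orthonormal.
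\item[(ii)] We have $\|h_\omega\|\leq\|1\|_\omega$, and $g_\omega h_\omega=1$ in the algebra of formal series.
\item[(iii)] Let $\omega_1,\dots,\omega_r$ be coercive Toeplitz forms with mutually equivalent norms. Then each coefficient of $h_{t_1\omega_1+\dots+t_r\omega_r}$ is a continuous function of $t$ on the simplex $\{t:\ t_j\geq0,\ \sum_jt_j=1\}$.
\end{enumerate}
\end{lemma}

\begin{proof}
We omit the subscript $\omega$ from $k,u,g,h$. The subspace $\cR:=\bigoplus_iV_i\cP_\omega$ is closed and contains every polynomial without constant term. Hence $\cP_\omega=\CC1+\cR$. Moreover,
$$
\langle V_i\xi,k\rangle_\omega=\langle S_i\iota\xi,1\rangle=0,\qquad\xi\in\cP_\omega.
$$
Therefore $\cR^\perp=\CC u$. The orthonormality follows from $V_i^*u=0$ and $V_j^*V_i=\delta_{ij}I$. This proves (i).

The estimate in (ii) is Bessel's inequality. Iterating the first assertion of (i), we obtain, for every $m\geq 0$,
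$$
1=\sum_{|\alpha|\leq m}\langle1,V_\alpha u\rangle_\omega V_\alpha u+\sum_{|\alpha|=m+1}V_\alpha V_\alpha^*1
$$
in $\cP_\omega$. Applying $\iota$ gives
$$
1=(P_mh)\,g+\sum_{|\alpha|=m+1}e_\alpha\,\iota(V_\alpha^*1).
$$
Thus $hg-1$ has no terms of degree at most $m$. Since $m$ is arbitrary, $hg=1$. In particular, $h$ has a nonzero constant term, so it is invertible as a formal series and $gh=1$.

In (iii), all the forms $\omega^t:=\sum_jt_j\omega_j$ have equivalent norms. They therefore have the same completion $\cP$ and the same operators $V_i$ and $\iota$. On $\cP$ we can write $\omega_j(\xi,\zeta)=\omega_1(G_j\xi,\zeta)$, where $G_j$ is positive and invertible with respect to $\omega_1$. The operator $G^t:=\sum_jt_jG_j$ is positive and invertible, and
$$
k^t:=k_{\omega^t}=(G^t)^{-1}k_{\omega_1}.
$$
Hence $k^t$ is a continuous, nonvanishing function of $t$. The coefficient of $e_\alpha$ in $h_{\omega^t}$ equals $\omega^t(1,V_\alpha k^t)/\omega^t(k^t,k^t)^{1/2}$, which is continuous.
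\end{proof}

We can now prove the lifting theorem. Note that the vectors $x$ in condition (ii) are not required to depend on $a$ in any regular way.

\begin{theorem}\label{lift}
Let $(\cH,T)$ and $(\cH',T')$ be modules, let $\Pi:\cH\to\cH'$ and $\Phi:F^2\to\cH'$ be module maps, and let $c>0$. The following statements are equivalent.
\begin{enumerate}
\item[(i)] There is a module map $\Psi:F^2\to\cH$ with $\Pi\Psi=\Phi$ and $\|\Psi\|\leq c$.
\item[(ii)] For every $a\in\PP$ there is $x\in\cH$ with $\Pi x=\Phi a$ and $\gamma_T(x)\leq c\|a\|$.
\end{enumerate}
\end{theorem}

\begin{proof}
If (i) holds, take $x:=\Psi a$. Then
$$
\sum_j\|p_j(T)x\|^2=\sum_j\|\Psi p_j(S)a\|^2
\leq c^2\|a\|^2\Bigl\|\sum_jp_j(S)^*p_j(S)\Bigr\|,
$$
which is (ii).

Conversely, assume (ii). Fix $0<\eps<1$ and an integer $N\geq0$. Let $\BB$ be the closed unit ball of $\cN_N$. We first choose liftings and dominating forms which depend continuously on $a\in\BB$.

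Regard $\cN_N$ as a real Euclidean space and choose a convex polytope lying between $\BB$ and $(1+\eps)\BB$. Triangulate it, and let $a_1,\dots,a_r$ be the vertices of the triangulation. Barycentric coordinates give continuous functions $t_j:\BB\to[0,1]$ such that
\begin{equation}\label{bary}
\sum_jt_j(a)=1,\qquad\sum_jt_j(a)a_j=a,\qquad a\in\BB.
\end{equation}
By (ii) and Lemma \ref{dom}, there are vectors $x_j\in\cH$ and Toeplitz forms $\sigma_j$ with
$$
\Pi x_j=\Phi a_j,\qquad\|1\|_{\sigma_j}=1,\qquad
\|p(T)x_j\|\leq c(1+\eps)\|p\|_{\sigma_j},\quad p\in\PP.
$$
Define further Toeplitz forms by
\begin{align*}
\tau_j(p,q)&:=\tfrac14\langle pa_j,qa_j\rangle,\\
\rho(p,q)&:=\langle p,q\rangle+\frac1r\sum_{l=1}^r\bigl(\sigma_l(p,q)+\tau_l(p,q)\bigr),\\
\omega_j&:=(1+4\eps)^{-1}(\sigma_j+\eps\tau_j+\eps\rho).
\end{align*}
Since $\|a_j\|\leq2$, we have $\tau_j(1,1)\leq1$, $\rho(1,1)\leq3$, and $\omega_j(1,1)\leq1$. Moreover,
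$$
\eps\rho\leq(1+4\eps)\,\omega_j\leq(r+1)\rho .
$$
Thus the forms $\omega_j$ are coercive and have mutually equivalent norms. For $a\in\BB$, put
$$
x(a):=\sum_jt_j(a)x_j,\qquad\omega(a):=\sum_jt_j(a)\omega_j .
$$
Then $\|1\|_{\omega(a)}\leq1$, and $\Pi x(a)=\Phi a$ by \eqref{bary}. The convexity of the square of a norm gives, for $p\in\PP$,
\begin{align}
\|p(T)x(a)\|^2&\leq\sum_jt_j(a)\|p(T)x_j\|^2\leq c_\eps^2\,\|p\|_{\omega(a)}^2,\label{est1}\\
\|pa\|^2&\leq\sum_jt_j(a)\|pa_j\|^2\leq\frac{20}{\eps}\,\|p\|_{\omega(a)}^2,\label{est2}
\end{align}
where $c_\eps:=c(1+\eps)(1+4\eps)^{1/2}$. These constants do not depend on $N$ or $r$.

Now consider the map defined by the constrained Poisson kernels of these forms,
$$
a\longmapsto P_NK_{V,u_{\omega(a)}}1=P_Nh_{\omega(a)},\qquad a\in\BB,
$$
where each kernel is computed in the inner product $\omega(a)$. By Lemma \ref{szego}, this map is continuous and takes $\BB$ into $\BB$. Brouwer's theorem provides $a\in\BB$ such that
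\begin{equation}\label{fix}
a=P_Nh_{\omega(a)}.
\end{equation}
Fix this $a$, write $\omega:=\omega(a)$, and let $u,g,h$ be given by \eqref{ugh}.

By \eqref{est1}, the formula $Up:=p(T)x(a)$ defines a module map $U:\cP_\omega\to\cH$ with $\|U\|\leq c_\eps$. Set $v_N:=Uu$. Since the vectors $V_\alpha u$ are orthonormal,
\begin{equation}\label{vN}
\|p(T)v_N\|=\|Up(V)u\|\leq c_\eps\|p\|,\qquad p\in\PP.
\end{equation}
For $p\in\PP$ we have $\Pi Up=p(T')\Phi a=\Phi(pa)$. Right multiplication by the polynomial $a$ is bounded on $F^2$, so this identity and \eqref{est2} extend by continuity:
$$
\Pi U\xi=\Phi\bigl((\iota\xi)a\bigr),\qquad
\|(\iota\xi)a\|^2\leq\frac{20}{\eps}\|\xi\|_\omega^2,\qquad\xi\in\cP_\omega .
$$
Taking $\xi=u$ and putting $f_N:=ga$, we obtain
\begin{equation}\label{fN}
\Pi v_N=\Phi f_N,\qquad\|f_N\|^2\leq20/\eps .
\end{equation}
Since $gh=1$, we have $f_N-1=g(a-h)$. By \eqref{fix}, this series has no terms of degree at most $N$.

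Keep $\eps$ fixed and let $N\to\infty$. The sequence $\{f_N\}$ is bounded in $F^2$ and converges coefficientwise to $1$, so it converges weakly to $1$. By \eqref{vN} with $p=1$, a subsequence of $\{v_N\}$ converges weakly to a vector $w_\eps$. Relations \eqref{vN} and \eqref{fN} yield
$$
\Pi w_\eps=\Phi1,\qquad\|p(T)w_\eps\|\leq c_\eps\|p\|,\quad p\in\PP.
$$
A further weak limit, along a sequence $\eps\to0$, gives a vector $v\in\cH$ which satisfies $\Pi v=\Phi1$ and \eqref{adm}. Then $\Psi:=K_{T,v}^*$ is a module map of norm at most $c$, and
$$
\Pi\Psi p=p(T')\Pi v=p(T')\Phi1=\Phi p,\qquad p\in\PP.
$$
Hence $\Pi\Psi=\Phi$, and (i) is proved.
\end{proof}

Call a module $(\cH,T)$ {\it column bounded} if $\gamma_T(x)\leq C\|x\|$ for some $C$ and all $x\in\cH$. Call it {\it $J$-constrained} if $p(T)=0$ for all $p\in J$. The module $\cN_J$ has both properties, because $p(B)=P_Jp(S)|_{\cN_J}$. The next result says that it is projective among the modules with these properties.

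\begin{corollary}\label{constr}
Let $J$ be a two-sided ideal of $\PP$, let $(\cH,T)$ be a column bounded $J$-constrained module, and let $\Pi:\cH\to\cH'$ be a surjective module map. Then every module map $\Phi:\cN_J\to\cH'$ has a lifting $\Psi:\cN_J\to\cH$.
\end{corollary}

\begin{proof}
By the open mapping theorem, the module map $\Phi P_J:F^2\to\cH'$ satisfies condition (ii) of Theorem \ref{lift} for some $c$. Let $K_{T,v}^*$ be the resulting lifting. For $p\in J$ we have $K_{T,v}^*p=p(T)v=0$. Thus, as in \cite[Theorem 1.1]{Po4}, the constraints force the range of the Poisson kernel into $\cN_J$, that is, $K_{T,v}^*=K_{T,v}^*P_J$. Put $\Psi:=K_{T,v}^*|_{\cN_J}$. Then $\Pi\Psi=\Phi$, and $\Psi B_if=K_{T,v}^*S_if=T_i\Psi f$ for $f\in\cN_J$.
\end{proof}

\bigskip

\section{Projective Hilbert modules}

In this section, we determine all the projective Hilbert modules over $A(\DD)$. From now on $n=1$, and the term Hilbert module has the meaning given in the Introduction. Projectivity is preserved by similarity, by finite direct sums, and by passing to direct summands.

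We use two known theorems. The first is Bourgain's version of Grothendieck's theorem for the disc algebra (\cite{B1}; see also \cite{Pi1}). {\it There is an absolute constant $\beta$ such that, for every bounded linear map $L$ from $A(\DD)$ to a Hilbert space and every finite family $\{f_j\}\subset A(\DD)$,}
$$
\sum_j\|Lf_j\|^2\leq\beta^2\|L\|^2\max_{|z|=1}\sum_j|f_j(z)|^2 .
$$
The operator $\sum_jp_j(S)^*p_j(S)$ is the Toeplitz operator with symbol $\sum_j|p_j|^2$, so its norm is the maximum of this symbol. Applying the theorem to $Lf:=f(T)x$, where $T$ has polynomial bound $M$, we get
\begin{equation}\label{bour}
\gamma_T(x)\leq\beta M\|x\|,\qquad x\in\cH.
\end{equation}

The second is Pisier's theorem (\cite{Pi2}; see also \cite{DaP}). {\it There is a bounded operator $X$ on $H^2\otimes\ell^2$ such that
\begin{equation}\label{pisier}
\begin{bmatrix}S^*\otimes I&X\\0&S\otimes I\end{bmatrix}
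\end{equation}
is polynomially bounded and is not similar to a contraction.}

\begin{theorem}\label{hardy}
The Hardy module $H^2\otimes\CC^m$ is projective for every finite $m$. More precisely, let $\cH$ have polynomial bound $M$, and let $\Pi:\cH\to\cH'$ be a module map such that each $y\in\cH'$ has a preimage of norm at most $\kappa\|y\|$. Then every module map $\Phi:H^2\otimes\CC^m\to\cH'$ has a lifting $\Psi$ with
$$
\|\Psi\|\leq\beta M\kappa\sqrt m\,\|\Phi\|.
$$
\end{theorem}

\begin{proof}
We may assume $\Phi\neq0$. Let $m=1$. For a polynomial $a$, choose $x\in\cH$ with $\Pi x=\Phi a$ and $\|x\|\leq\kappa\|\Phi\|\|a\|$. By \eqref{bour}, condition (ii) of Theorem \ref{lift} holds with $c=\beta M\kappa\|\Phi\|$, and the lifting exists.

For general $m$, lift the restriction of $\Phi$ to each of the $m$ copies of $H^2$, and let $\Psi$ be the row formed by these liftings. Finally, a constant $\kappa$ exists for every surjective $\Pi$, by the open mapping theorem.
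\end{proof}

The following is the main result of the paper.

\begin{theorem}\label{main}
A Hilbert module $(\cE,T)$ over the disc algebra is projective if and only if $T$ is similar to an isometry with finite-dimensional cokernel.
\end{theorem}

\begin{proof}
We first recall the fact, due to \cite{CCFW}, that a unitary operator $W$ defines a projective module. Let $\Pi:(\cH,R)\to(\cH',R')$ be a surjective module map, let $L$ be a bounded linear right inverse of $\Pi$, and let $\Phi W=R'\Phi$. The operators $R^kL\Phi W^{-k}$ are uniformly bounded, and $\Pi R^kL\Phi W^{-k}=\Phi$ for every $k\geq0$. Their Banach limit $\Psi$ in the weak operator topology satisfies $\Pi\Psi=\Phi$ and $R\Psi W^{-1}=\Psi$, so it is a lifting. The Wold decomposition and Theorem \ref{hardy} now show that every isometry with finite-dimensional cokernel is projective.

Conversely, assume that $(\cE,T)$ is projective, and fix $y\in\cE$. The operator $T^*$ is polynomially bounded. By \eqref{bour} and Lemma \ref{dom}, there are an isometry $V$ on a Hilbert space $\cP$, a unit vector $\xi\in\cP$, and a bounded operator $U:\cP\to\cE$ such that
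$$
UV=T^*U,\qquad U\xi=y .
$$
Thus $U^*:(\cE,T)\to(\cP,V^*)$ is a module map. Extend $V$ to a unitary operator $W$ on a space $\cL\supseteq\cP$. The orthogonal projection $P:\cL\to\cP$ satisfies $PW^*=V^*P$, so it is a surjective module map from $(\cL,W^*)$ to $(\cP,V^*)$. By projectivity, there is a bounded operator $\Psi_y:\cE\to\cL$ with
$$
P\Psi_y=U^*,\qquad\Psi_yT=W^*\Psi_y .
$$
For $x\in\cE$ and $k\geq0$, it follows that
$$
|\langle x,y\rangle|=|\langle P\Psi_yx,\xi\rangle|\leq\|\Psi_yx\|=\|\Psi_yT^kx\|\leq\|\Psi_y\|\,\|T^kx\|.
$$
Since $y$ is arbitrary, the set
$$
\{x\in\cE:\ \|T^kx\|\leq1\text{ for some }k\geq0\}
$$
is weakly bounded, and hence bounded. Consequently, there is $\delta>0$ such that
$$
\delta\|x\|\leq\|T^kx\|\leq M\|x\|,\qquad x\in\cE,\quad k\geq0,
$$
where $M$ is the polynomial bound of $T$. As in Sz.-Nagy's argument \cite{Sz}, a Banach limit $\LIM_k\langle T^kx,T^kx'\rangle$ defines an equivalent inner product on $\cE$ for which $T$ is an isometry.

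Suppose that this isometry has an infinite-dimensional cokernel. Then $H^2\otimes\ell^2$ is a direct summand of it, and is therefore projective. The projection onto the second coordinate is a surjective module map from the module \eqref{pisier} to $H^2\otimes\ell^2$, so it has a right inverse which is a module map. The operator \eqref{pisier} is then similar to the contraction $(S^*\otimes I)\oplus(S\otimes I)$, contrary to Pisier's theorem. Hence the cokernel is finite-dimensional.
\end{proof}

Taking adjoints, we see that the injective Hilbert modules (with respect to module maps which are bounded below) are those similar to a coisometry with finite-dimensional kernel. In terms of operator equations, projectivity reads as follows.

\begin{corollary}\label{comm}
Let $T\in B(\cK)$ be polynomially bounded, let $V\in B(\cE)$ be an isometry with $\dim\ker V^*<\infty$, and let $X\in B(\cE,\cK)$. Then
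$$
R:=\begin{bmatrix}T&X\\0&V\end{bmatrix}
$$
is polynomially bounded if and only if $X=YV-TY$ for some $Y\in B(\cE,\cK)$. In this case $R$ is similar to $T\oplus V$.
\end{corollary}

\begin{proof}
If $R$ is polynomially bounded, lift the identity of $\cE$ through the projection $\cK\oplus\cE\to\cE$. The lifting has the form $\Psi\xi=Y\xi\oplus\xi$, and the relation $R\Psi=\Psi V$ means that $TY+X=YV$. Conversely, this equation gives
$$
R\begin{bmatrix}I&Y\\0&I\end{bmatrix}=\begin{bmatrix}I&Y\\0&I\end{bmatrix}\begin{bmatrix}T&0\\0&V\end{bmatrix},
$$
so $R$ is similar to the polynomially bounded operator $T\oplus V$.
\end{proof}

\begin{corollary}\label{quot}
A Hilbert module is the image of a projective module under a module map if and only if its operator is similar to a contraction $C$ with $\rank(I-CC^*)<\infty$. In particular, the category of Hilbert modules over $A(\DD)$ does not have enough projectives.
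\end{corollary}

\begin{proof}
Let $V$ be the minimal isometric dilation of a contraction $C\in B(\cE)$. Then $P_\cE V=CP_\cE$ and $\dim\ker V^*=\rank(I-CC^*)$; see \cite[Chapter II]{SzF}. This proves that the condition is sufficient.

Conversely, by Theorem \ref{main} and the open mapping theorem, an image of a projective module is similar to $C:=P_\cM V|_\cM$, where $V$ is an isometry with finite-dimensional cokernel and $V^*\cM\subseteq\cM$. Then $I-CC^*=P_\cM(I-VV^*)|_\cM$ has finite rank. The zero operator on an infinite-dimensional space does not satisfy the condition, which proves the last assertion.
\end{proof}

\bigskip

\section{Characteristic functions and similarity}

In this section, we apply the preceding results to polynomially bounded operators which have a contraction of finite defect as a quotient or as a restriction.

For a contraction $C\in B(\cE)$, we use the notation of \cite{Po4} and let $\cD_C$ and $\cD_{C^*}$ be the closed ranges of $I-CC^*$ and $I-C^*C$, respectively. Assume that $C$ is {\it pure}, i.e., $C^{*k}\to0$ strongly. Then the Poisson kernel $K:=K_C:\cE\to H^2\otimes\cD_C$ is an isometry and $K^*$ is a module map. The characteristic function of $C$ is an isometric module map $\Theta:H^2\otimes\cD_{C^*}\to H^2\otimes\cD_C$, and $I-\Theta\Theta^*=KK^*$ (see \cite[Chapter VI]{SzF} and \cite[Theorem 2.1]{Po4}). In other words, the sequence
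\begin{equation}\label{res}
0\longrightarrow H^2\otimes\cD_{C^*}\xrightarrow{\ \Theta\ }H^2\otimes\cD_C\xrightarrow{\ K^*\ }\cE\longrightarrow0
\end{equation}
is exact.

An {\it extension} of $\cE$ by a Hilbert module $\cK$ is an exact sequence of Hilbert modules
\begin{equation}\label{ext}
0\longrightarrow\cK\xrightarrow{\ j\ }\cH\xrightarrow{\ \Pi\ }\cE\longrightarrow0 .
\end{equation}
Two extensions are {\it equivalent} if there is an invertible module map $Z:\cH\to\cH'$ with $Zj=j'$ and $\Pi'Z=\Pi$. Given a module map $\Gamma:H^2\otimes\cD_{C^*}\to\cK$, define the quotient module
$$
\HH_\Gamma:=\bigl[(H^2\otimes\cD_C)\oplus\cK\bigr]\big/\bigl\{\Theta f\oplus\Gamma f:\ f\in H^2\otimes\cD_{C^*}\bigr\}.
$$
The subspace that is factored out is closed, because $\Theta$ is an isometry. By the exactness of \eqref{res}, the maps
$$
j_\Gamma y:=[0\oplus(-y)],\qquad\Pi_\Gamma[f\oplus y]:=K^*f
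$$
make $\HH_\Gamma$ an extension of $\cE$ by $\cK$. When the defect is finite, this model accounts for all extensions.

\begin{theorem}\label{model}
Let $C\in B(\cE)$ be a pure contraction with $\dim\cD_C<\infty$, and let $\cK$ be any Hilbert module. Every extension of $\cE$ by $\cK$ is equivalent to some $\HH_\Gamma$. Moreover, $\HH_\Gamma$ and $\HH_{\Gamma'}$ are equivalent if and only if $\Gamma-\Gamma'=Y\Theta$ for some module map $Y:H^2\otimes\cD_C\to\cK$.
\end{theorem}

\begin{proof}
Consider an extension \eqref{ext}. By Theorem \ref{hardy}, there is a module map $\Psi:H^2\otimes\cD_C\to\cH$ with $\Pi\Psi=K^*$. Since $\Pi\Psi\Theta=0$, we have $\Psi\Theta=j\Gamma$ for a module map $\Gamma$. The module map
$$
f\oplus y\longmapsto\Psi f-jy
$$
is onto $\cH$. If $f\oplus y$ is in its kernel, then $K^*f=0$. Hence $f=\Theta f_1$ for some $f_1$, and then $y=\Gamma f_1$. Conversely, all such vectors are in the kernel. Thus the map induces an equivalence of $\HH_\Gamma$ with \eqref{ext}.

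If $\Gamma-\Gamma'=Y\Theta$, then $f\oplus y\mapsto f\oplus(y-Yf)$ induces an equivalence of $\HH_\Gamma$ with $\HH_{\Gamma'}$. Conversely, let $Z$ be such an equivalence. Put $\Psi_\Gamma f:=[f\oplus0]$, so that $\Pi_\Gamma\Psi_\Gamma=K^*$ and $\Psi_\Gamma\Theta=j_\Gamma\Gamma$. Since $\Pi_{\Gamma'}(Z\Psi_\Gamma-\Psi_{\Gamma'})=0$, there is a module map $Y$ with
$$
Z\Psi_\Gamma-\Psi_{\Gamma'}=j_{\Gamma'}Y .
$$
Composing with $\Theta$ and using the injectivity of $j_{\Gamma'}$, we obtain $\Gamma-\Gamma'=Y\Theta$.
\end{proof}

Purity is not needed for the following three-space theorem.

\begin{theorem}\label{three}
Let
$$
R=\begin{bmatrix}C_1&X\\0&C_2\end{bmatrix}\in B(\cH_1\oplus\cH_2)
$$
be polynomially bounded, where $C_1$ and $C_2$ are contractions. If $I-C_1^*C_1$ or $I-C_2C_2^*$ has finite rank, then $R$ is similar to a contraction.
\end{theorem}

\begin{proof}
Passing to $R^*$ interchanges the two hypotheses, so we may assume that $I-C_2C_2^*$ has finite rank. The minimal isometric dilation $V\in B(\cL)$ of $C_2$ is then projective, as in the proof of Corollary \ref{quot}. Lift the module map $P_{\cH_2}:\cL\to\cH_2$ to a module map $\Psi:\cL\to\cH_1\oplus\cH_2$. The operator
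$$
\cL\oplus\cH_1\to\cH_1\oplus\cH_2,\qquad\xi\oplus y\longmapsto\Psi\xi+(y\oplus0),
$$
is surjective and intertwines $V\oplus C_1$ with $R$. Hence $R$ is similar to the compression of the contraction $V\oplus C_1$ to the orthogonal complement of the kernel of this operator.
\end{proof}

The operator \eqref{pisier} shows that the rank condition cannot be omitted.

We finally return to the constrained setting. For a nonconstant inner function $\theta$, let $S(\theta)$ be the compression of $S$ to $\cN_\theta:=H^2\ominus\theta H^2$. We say that a Hilbert module $(\cH,T)$ is {\it $\theta$-constrained} if its polynomial calculus extends to a bounded homomorphism on $H^\infty$ which is continuous from the weak$^*$ topology to the weak operator topology and satisfies $\theta(T)=0$.

\begin{proposition}\label{inner}
Let $(\cH,T)$ be a $\theta$-constrained Hilbert module and let $m<\infty$.
\begin{enumerate}
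\item[(i)] If $\Pi:\cH\to\cH'$ is a surjective module map, then every module map $\Phi:\cN_\theta\otimes\CC^m\to\cH'$ has a lifting.
\item[(ii)] If $\cM$ is an invariant subspace of $T$ and $T|_\cM$ is similar to $S(\theta)\otimes I_{\CC^m}$, then $\cM$ has a closed complement which is invariant under $T$.
\end{enumerate}
\end{proposition}

\begin{proof}
In (i) we may take $m=1$. By Theorem \ref{hardy}, the map $\Phi P_{\cN_\theta}$ has a lifting $\Psi:H^2\to\cH$. Approximating $\theta$ by its Fej\'er means, we get $\Psi\theta(S)=\theta(T)\Psi=0$. Thus $\Psi=\Psi P_{\cN_\theta}$, and $\Psi|_{\cN_\theta}$ is a lifting of $\Phi$, as in Corollary \ref{constr}.

For (ii), put $\tilde\theta(z):=\overline{\theta(\bar z)}$. The module $(\cH,T^*)$ is $\tilde\theta$-constrained, and $S(\theta)^*$ is unitarily equivalent to $S(\tilde\theta)$. By (i), the surjective module map $P_\cM:(\cH,T^*)\to(\cM,(T|_\cM)^*)$ has a right inverse $\Psi$ which is a module map. Then $\Psi^*:\cH\to\cM$ intertwines $T$ with $T|_\cM$ and is the identity on $\cM$. Its kernel is the required complement.
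\end{proof}

\begin{remark}
For $n\geq2$, Corollary \ref{constr} applies to the ideals generated by the polynomials $e_ie_j-q_{ji}e_je_i$, $1\leq i<j\leq n$. In particular, the symmetric Fock space is projective among the column bounded commuting $n$-tuples. In several variables, column boundedness is a hypothesis of our result. We have removed it only for $n=1$, by means of \eqref{bour}.
\end{remark}

\end{document}
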